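\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\oH}{H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Deflt}{Def_{lt}}

\subjclass[2020]{Primary: 32J27; Secondary: 14J42}
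\keywords{Simple K\"ahler manifolds, singular symplectic varieties, moduli spaces of sheaves on K3 surfaces}

\begin{document}

\title[Simple K\"ahler manifolds beyond tori and hyperk\"ahler orbifolds]{Simple K\"ahler manifolds that do not come from tori or hyperk\"ahler orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that every simple compact K\"ahler manifold is obtained from a torus or a hyperk\"ahler manifold by bimeromorphic and finite maps. The first counterexample has dimension four, the lowest possible. Deforming singular moduli spaces of sheaves on K3 surfaces, we show that the conjecture remains false when hyperk\"ahler orbifolds are allowed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
A compact K\"ahler manifold of dimension at least two is \emph{simple} if its very general point lies on no proper subvariety of positive dimension. By work of Fujiki and Campana, simple manifolds are the basic non-algebraic pieces in the bimeromorphic classification of compact K\"ahler manifolds (see \cite{Fujiki}, and \cite{Campana} for a recent account). The classical examples are very general tori and very general hyperk\"ahler manifolds.

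Two compact varieties are \emph{isogenous} if a third one maps onto both by generically finite morphisms. This is the equivalence relation generated by bimeromorphic and finite maps, and it preserves simplicity. The following expectation is formulated, for instance, in the survey of H\"oring and Peternell \cite{HP}. See \cite{CDV} for related conjectures and \cite{MP} for the model-theoretic context.

\begin{conjecture}
Every simple compact K\"ahler manifold is isogenous to a complex torus or to a hyperk\"ahler manifold.
\end{conjecture}

It holds for surfaces by Kodaira's classification, and for threefolds by the K\"ahler minimal model program (\cite{CHP,HP}). Our first result is that it fails in dimension four. Let us call \emph{correspondence} between $Z$ and $M$ an irreducible subvariety $\Gamma\subsetneq Z\times M$ that surjects onto both factors. Isogenies and dominant meromorphic maps $Z\dashrightarrow M$ give correspondences.

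\begin{thmA}[Theorem~\ref{thm:Weyl}]
In each of the dimensions $4$, $8$ and $16$ there is a simply connected simple compact K\"ahler manifold that has no correspondence with any compact K\"ahler manifold with torsion canonical class. In particular, it is isogenous neither to a torus nor to a hyperk\"ahler manifold.
\end{thmA}

The statement covers all hyperk\"ahler manifolds, and not only those of known deformation type. Since the fourfold in Theorem~A is built from a symplectic orbifold, it is natural to try to repair the conjecture by admitting orbifolds, that is, Fujiki's V-manifolds (\cite{FujikiV}). Our second result says that this is not enough.

\begin{thmB}[Theorem~\ref{thm:moduli}]
For all integers $m,d\geq2$ there is a simply connected simple compact K\"ahler manifold of dimension $2dm^2+2$ that has no correspondence with any compact K\"ahler orbifold with torsion canonical class.
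\end{thmB}

This includes every dimension $\geq18$ congruent to $2$ modulo $8$. We do not know the lowest dimension in which the orbifold version fails. Our examples carry a generically symplectic $2$-form, so they are compatible with Campana's weaker conjecture that a simple manifold is Kummer or bimeromorphically irreducible symplectic (\cite{Campana}).

It is well understood that the minimal model program leads to singular symplectic varieties as possible models of simple manifolds (\cite{CDV,BGL,Campana}). The issue is whether their singularities can be removed by an isogeny. One has to control all finite covers, and also all finite quotients, because a quotient of a terminal variety may have a crepant resolution. We therefore look for varieties that have neither. We say that a $\Q$-factorial terminal primitive symplectic variety $X$ of dimension at least $4$ is \emph{solitary} if
\[ \pi_1(X_{\reg})=1,\qquad \oH^{1,1}(X,\Q)=0,\qquad \Aut(X)=1. \]

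\begin{thmC}[Theorem~\ref{thm:solitary}]
A solitary variety $X$ is simple, and every compact variety isogenous to $X$ is bimeromorphic to $X$. If $X$ has a correspondence with a compact K\"ahler manifold (resp.\ orbifold) with torsion canonical class, then $X$ is itself a manifold (resp.\ an orbifold).
\end{thmC}

The proof of simplicity follows the one given by Campana, Oguiso and Peternell in the smooth case (\cite[Section~2]{COP}).

To produce solitary varieties, we deform a projective variety $X_0$ whose group $\Aut_0(X_0)$ of automorphisms acting trivially on $\oH^2$ is trivial. In the smooth case this group is a deformation invariant, by Hassett and Tschinkel (\cite{HT}). For singular symplectic varieties, and for moduli spaces of sheaves on K3 surfaces in particular, it has recently been studied by Denisi and Onorati (\cite{DO}). We include proofs of the facts about $\Aut_0$ that we need, and we claim no priority for them. For Theorem~A, the variety $X_0$ is a terminalisation of the quotient of an abelian variety by a Weyl group of type $G_2$, $F_4$ or $E_8$. For Theorem~B, it is a Beauville--Mukai system with non-primitive Mukai vector.

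\subsection*{Structure of the paper}
Section~\ref{sec:prel} states the known results that we use. Theorem~C is proved in Section~\ref{sec:solitary}, and Section~\ref{sec:def} gives a criterion for the existence of solitary deformations. We apply it to Weyl group quotients in Section~\ref{sec:Weyl} and to moduli spaces of sheaves in Section~\ref{sec:moduli}, obtaining Theorems~A and~B.

\section{Preliminaries}\label{sec:prel}
A variety is a reduced and irreducible complex space. An orbifold is a normal variety with quotient singularities. A finite morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one.

\subsection{Primitive symplectic varieties}
A normal variety is \emph{symplectic} if its smooth locus carries a symplectic form $\sigma$ that extends to a resolution. Its singularities are then canonical. They are terminal if and only if the singular locus has codimension at least $4$ (\cite{Namikawa}). A compact K\"ahler symplectic variety $X$ is \emph{primitive} if $\oH^1(X,\sO_X)=0$ and $\oH^0(X_{\reg},\Omega^2)=\C\sigma$. As in \cite{BL}, we say that $X$ is $\Q$-factorial if every reflexive sheaf of rank one has an invertible reflexive power.

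\begin{thm}[\cite{BL}]\label{thm:BL}
Let $X$ be a primitive symplectic variety.
\begin{enumerate}
\item The Hodge structure on $\oH^2(X,\Q)$ is pure, and every rational $(1,1)$-class has a multiple that is the class of a line bundle.
\item The Beauville--Bogomolov--Fujiki form $q$ on $\oH^2(X,\Q)$ is non-degenerate and compatible with the Hodge structure. It has signature $(1,b_2-3)$ on real $(1,1)$-classes, and it is positive on K\"ahler classes. The top self-intersection is a positive multiple of a power of $q$.
\item There is a universal locally trivial deformation over a smooth germ $\Deflt(X)$, and its fibres $X_t$ are primitive symplectic. The period map identifies $\Deflt(X)$ with a germ of the quadric $\{q=0\}\subset\mathbb{P}\oH^2(X,\C)$. A line bundle extends over the locus where its class stays of type $(1,1)$.
\item If $X$ is $\Q$-factorial, then so are its small locally trivial deformations.
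\item If $X$ has a rational $(1,1)$-class of positive square, then $X$ is projective.
\end{enumerate}
\end{thm}

Locally trivial families are locally topologically trivial, compatibly with the singular loci (\cite[Proposition~5.1]{AV}). Hence $\pi_1(X_{t,\reg})$ does not depend on $t$.

\subsection{Two structure theorems}
We write $a(X)$ for the algebraic dimension of $X$.

\begin{thm}[\cite{Fujiki}, see also \cite{Campana}]\label{thm:Fujiki}
Let $X$ be a compact K\"ahler variety of positive dimension with $a(X)=0$. Then there is a dominant meromorphic map from $X$ to a compact K\"ahler manifold isogenous to $N^r$, where $r\geq1$ and $N$ is a simple compact K\"ahler manifold.
\end{thm}

\begin{thm}[{\cite[Theorem~A]{BGL}}]\label{thm:BGL}
A compact K\"ahler variety with log terminal singularities and torsion canonical class has a quasi-\'etale cover that is a product of a torus, projective varieties and primitive symplectic varieties.
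\end{thm}

\begin{rem}\label{rem:class}
The class of compact K\"ahler manifolds (resp.\ orbifolds) with torsion canonical class is closed under taking quasi-\'etale covers. It is also closed under taking connected components of general fibres of surjective morphisms. This follows from purity of the branch locus, Sard's theorem and adjunction, applied in local uniformising charts.
\end{rem}

\section{Solitary symplectic varieties}\label{sec:solitary}
This section is devoted to the following result.

\begin{thm}\label{thm:solitary}
Let $X$ be a solitary variety.
\begin{enumerate}
\item Every compact variety isogenous to $X$ is bimeromorphic to $X$.
\item $X$ is simple.
\item Let $Z$ be a compact K\"ahler manifold (resp.\ orbifold) with torsion canonical class. If there is a correspondence between $Z$ and $X$, then $X$ is a manifold (resp.\ an orbifold).
\end{enumerate}
\end{thm}

\subsection{Maps to a solitary variety}
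Let $X$ be solitary of dimension $2n$, and let $X^{(e)}$ be its $e$-th symmetric power.

\begin{lem}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item $X$ contains no divisors and no curves.
\item Every meromorphic map from a normal compact variety to $X^{(e)}$ is holomorphic.
\item Every generically finite morphism from a compact variety onto $X$ is bimeromorphic.
\item The diagonal is the only correspondence of dimension $2n$ in $X\times X$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A divisor is $\Q$-Cartier, so it has a class in $\oH^{1,1}(X,\Q)$. Integration over a curve is a rational linear form on $\oH^2(X,\Q)$ that vanishes on $\sigma$, so it is $q$-dual to a class in $\oH^{1,1}(X,\Q)$. Both classes would be non-zero, because $X$ is K\"ahler.

(2) By (1) there are no curves in $X^e$, hence none in $X^{(e)}$. The graph of the map is a proper modification of its source, so its fibres are Moishezon by Hironaka's Chow lemma. They embed in $X^{(e)}$, and so they are finite. By normality the modification is an isomorphism.

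(3) Normalise the source and let $X'\to X$ be the finite part of the Stein factorisation. Its branch locus contains no divisor. By purity it is \'etale over $X_{\reg}$, which is simply connected, so it has degree one.

(4) By (3) such a correspondence is the graph of a bimeromorphic map. By (2) this map and its inverse are holomorphic, and $\Aut(X)=1$.
\end{proof}

\begin{lem}\label{lem:small}
Let $Z$ be a normal compact variety with torsion canonical class, and let $f\colon Z\to X^{(e)}$ be surjective and generically finite. Then $f$ contracts no divisor.
\end{lem}
\begin{proof}
Since $\dim X\geq4$, the singular locus of the symplectic variety $X^{(e)}$ has codimension at least $4$. Thus $X^{(e)}$ is terminal. The pull-back of its volume form is then a non-zero section of $\omega_Z$ that vanishes along every contracted divisor (cf.\ the proof of \cite[Proposition~5.20]{KM}). A power of this section is a holomorphic function on $Z$, so it vanishes along no divisor.
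\end{proof}

\begin{prop}\label{prop:iso}
Let $Z$ be a compact K\"ahler orbifold with torsion canonical class. Then every surjective generically finite morphism $f\colon Z\to X$ is an isomorphism.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:basic} and~\ref{lem:small}, the morphism $f$ is an isomorphism in codimension one. Hence $Z$ is a primitive symplectic variety. The fibres of $f$ are Moishezon, so it is enough to show that $f$ contracts no curve.

Suppose that $C$ is a contracted curve, and let $c\in\oH^{1,1}(Z,\Q)$ be the non-zero class that is $q$-dual to $C$. Let $\omega$ be a K\"ahler class on $X$. Then $f^*\omega$ is a limit of K\"ahler classes and has positive top self-intersection, so $q(f^*\omega)>0$. Since $q(c,f^*\omega)=0$, we get $c\cdot C=q(c)<0$. Thus there is a line bundle $L$ on $Z$ with $L\cdot C\neq0$.

As $X$ is $\Q$-factorial, the $k$-th reflexive power of $f_*L$ is a line bundle $L'$ for some $k>0$. The line bundles $f^*L'$ and $L^{\otimes k}$ agree in codimension one, hence everywhere. This gives $L\cdot C=0$, a contradiction.
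\end{proof}

\subsection{Correspondences with a product}
The next lemma is a variant of a standard argument on simple manifolds (cf.\ \cite{Fujiki,Campana}).

\begin{lem}\label{lem:slice}
Let $X$ be a simple variety and let $Z=Z_1\times\dots\times Z_s$ be a product of compact varieties. Let $\Gamma\subsetneq Z\times X$ be a correspondence. Then $\Gamma\to Z$ is generically finite. Moreover, there is an index $i$ such that, for $z'$ in a Zariski dense subset of $\prod_{j\neq i}Z_j$, the fibre $\Gamma_{z'}\subset Z_i\times X$ contains a correspondence of dimension $\dim Z_i$.
\end{lem}
\begin{proof}
The general fibres of $\Gamma\to Z$ are proper analytic subsets of $X$ of pure dimension, and they cover a non-empty open subset of $X$. As $X$ is simple, they are finite.

It follows that, near a general point, $\Gamma$ is the graph of a holomorphic submersion $\psi\colon U_1\times\dots\times U_s\to X$, with $U_j\subset Z_j$ open. After shrinking, we can choose $i$ such that the differential of $\psi$ along $U_i$ vanishes nowhere. For $z=(z_i,z')$ outside a meagre set, $\psi(z)$ is a very general point of $X$. Consider the component of $\Gamma_{z'}$ through $(z_i,\psi(z))$. It has dimension $\dim Z_i$ and surjects onto $Z_i$. Its image in $X$ has positive dimension and contains $\psi(z)$, so this image is $X$.
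\end{proof}

\subsection{Proof of Theorem~\ref{thm:solitary}}
(1) Let $V$ be isogenous to $X$. By Lemma~\ref{lem:basic}(3) there is a dominant generically finite map $f\colon X\dashrightarrow V$. Suppose that $\deg f>1$. Then the pairs of distinct points in general fibres of $f$ give a correspondence of dimension $2n$ in $X\times X$ other than the diagonal. This contradicts Lemma~\ref{lem:basic}(4).

\smallskip
(2) As $X$ has no divisors, $a(X)=0$. Let $X\dashrightarrow V$ be as in Theorem~\ref{thm:Fujiki}, with $V$ isogenous to $N^r$. Neither $V$ nor $N$ is projective, so both have non-zero holomorphic $2$-forms by Kodaira's criterion. Such a form on $V$ pulls back to a non-zero multiple of $\sigma$, whence $\dim V=\dim X$. By (1), $X$ is bimeromorphic to $N^r$. Therefore $1=h^{2,0}(N^r)\geq r$, and $X$ is bimeromorphic to $N$.

\smallskip
(3) Let $\Gamma$ be a correspondence between $Z$ and $X$. We replace $Z$ first by the cover of Theorem~\ref{thm:BGL}, and then, using Lemma~\ref{lem:slice}, by one of its factors. By Remark~\ref{rem:class} the hypotheses on $Z$ are preserved. Now $\Gamma\to Z$ is generically finite, say of degree $e$. If $Z$ were projective, then $\Gamma$ and $X$ would be Moishezon. So $Z$ is a torus or a primitive symplectic variety. By Lemma~\ref{lem:basic}(2), the general fibres of $\Gamma\to Z$ define a morphism
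\[ \varphi\colon Z\longrightarrow X^{(e)}. \]

We claim that $\varphi$ is surjective. Over a small general open subset of $Z$, the variety $\Gamma$ is the union of the graphs of $e$ distinct submersions $\psi_1,\dots,\psi_e$. Let $\Sigma\subset X^e$ be the smallest analytic subset containing the image of $(\psi_1,\dots,\psi_e)$. It is irreducible, it lies over $\varphi(Z)$, it surjects onto every factor, and it is contained in no diagonal $\{x_i=x_j\}$.

Suppose that $\Sigma\neq X^e$. Then there is $r\geq1$ such that $\Sigma$ surjects onto the product of the first $r$ factors, while its image $\Sigma'\subset X^r\times X$ in the first $r+1$ factors is a proper subvariety. We apply Lemma~\ref{lem:slice} to $\Sigma'$. By Lemma~\ref{lem:basic}(4), the correspondences that it produces are all equal to the diagonal. Hence $\Sigma'$ contains $\{x_i=x_{r+1}\}$ for some $i\leq r$. Both varieties have dimension $2nr$, so they coincide. This contradiction proves the claim.

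Next, we may assume that $\varphi$ is generically finite. If $Z$ is a torus, the Stein factorisation of $\varphi$ is a quotient torus, and we replace $Z$ by it. If $Z$ is primitive symplectic, the symplectic form of $X^{(e)}$ pulls back to a non-zero multiple of that of $Z$, so the two dimensions agree.

Let $Z'$ be the normalisation of a component of $Z\times_{X^{(e)}}X^e$ that dominates $Z$. The finite map $Z'\to Z$ is \'etale outside the preimage of the diagonals. This preimage has codimension at least two by Lemma~\ref{lem:small}. Let $F$ be a connected component of a general fibre of the composition $Z'\to X^e\to X^{e-1}$, where the second map forgets the first coordinate. By Remark~\ref{rem:class}, $F$ is a compact K\"ahler manifold (resp.\ orbifold) with torsion canonical class. The first coordinate is a generically finite surjection $F\to X$, and it is an isomorphism by Proposition~\ref{prop:iso}. \qed

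\section{Solitary deformations}\label{sec:def}
For a primitive symplectic variety $X$, let $\Aut_0(X)$ be the group of automorphisms acting trivially on $\oH^2(X,\Z)$. Our aim here is the following criterion.

\begin{thm}\label{thm:def}
Let $X_0$ be a projective, $\Q$-factorial and terminal primitive symplectic variety with $\dim X_0\geq4$ and $b_2(X_0)\geq5$. Assume that $X_{0,\reg}$ is simply connected and that $\Aut_0(X_0)=1$. Then $X_t$ is solitary for very general $t$ in a non-empty open subset of $\Deflt(X_0)$.
\end{thm}

Let $D$ be a small representative of $\Deflt(X_0)$. By Theorem~\ref{thm:BL}(3), the family over $D$ is universal at each of its points. We put
\[ D^{\mathrm{triv}}=\{t\in D\mid \Aut_0(X_t)=1\}. \]
Around a point $t\in D$ we use the chart
\begin{equation}\label{eq:chart}
\oH^{1,1}(X_t,\C)\ni z\longmapsto\Big[\sigma_t+z-\frac{q(z)}{2q(\sigma_t,\bar\sigma_t)}\,\bar\sigma_t\Big]
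\end{equation}
of the period quadric. In this chart, the locus where $a\in\oH^{1,1}(X_t)$ stays of type $(1,1)$ is the linear hyperplane $a^\perp$.

\subsection{Automorphisms in families}
The first lemma is proved as in the smooth case (\cite{HT}).

\begin{lem}\label{lem:closed}
The subset $D^{\mathrm{triv}}$ is closed in $D$.
\end{lem}
\begin{proof}
Let $1\neq g\in\Aut_0(X_t)$. By universality, $g$ extends to an automorphism of the family covering an automorphism of the germ $(D,t)$. The latter preserves periods, so it is the identity. Thus $g$ extends to a non-trivial element of $\Aut_0(X_s)$ for all $s$ near $t$.
\end{proof}

The second is a well-known version of a theorem of Matsusaka and Mumford (\cite{MM}).

\begin{lem}\label{lem:MM}
Let $\cY\to B$ be a locally trivial family of primitive symplectic varieties, with a relatively ample line bundle $\cL$. Then the relative group of polarised automorphisms is finite and unramified over $B$.
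\end{lem}
\begin{proof}
Locally on $B$, the family is pulled back from a locally closed subscheme of a Hilbert scheme, parametrising varieties with canonical singularities and trivial canonical bundle. We may work over this subscheme. The fibres of the relative automorphism group are linear algebraic groups acting faithfully on varieties that are not uniruled. They are therefore finite and reduced.

It remains to check the valuative criterion of properness. Let $(B,0)$ be a smooth pointed curve with local parameter $\tau$, and let $g$ be a polarised automorphism over $B\setminus\{0\}$. It has finite order, so it multiplies a generator $\Omega$ of $\omega_{\cY/B}$ by a root of unity. By inversion of adjunction (\cite[Theorem~5.50]{KM}) the pair $(\cY,\cY_0)$ is purely log terminal. Hence $\cY_0$ is the only divisor over $\cY$ along which $\Omega\wedge d\tau/\tau$ has a pole, and neither $g$ nor $g^{-1}$ contracts it. So $g$ is an isomorphism in codimension one. As it preserves $\cL$, it is regular.
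\end{proof}

\begin{prop}\label{prop:hyperplane}
Let $t\in D^{\mathrm{triv}}$, let $a$ be an ample class on $X_t$, and let $D'\subset D$ be a ball centred at $t$ in the chart \eqref{eq:chart}. Then $D'\cap a^\perp\subset D^{\mathrm{triv}}$.
\end{prop}
\begin{proof}
Let $B_\pm\subset D'\cap a^\perp$ be the open subsets where $\pm a$ is ample. They are disjoint, and $t\in B_+$. By Theorem~\ref{thm:BL}(5), their union contains the locus of Picard rank one. This locus is the complement of countably many hypersurfaces, so it is connected and dense. Hence $B_+$ is connected and dense.

Consider the relative group of polarised automorphisms over $B_+$. Its identity section is open by Lemma~\ref{lem:MM}, and the action on $\oH^2$ is locally constant. Every element of $\Aut_0(X_s)$ preserves the polarisation, because $\oH^1(X_s,\sO)=0$. So the non-trivial elements of the groups $\Aut_0(X_s)$ form a closed subset of the relative group. By finiteness, its image $B_+\setminus D^{\mathrm{triv}}$ is closed in $B_+$. This image is also open, by Lemma~\ref{lem:closed}, and it does not contain $t$. Thus $B_+\subset D^{\mathrm{triv}}$, and we conclude by taking closures.
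\end{proof}

\subsection{Proof of Theorem~\ref{thm:def}}
Let $h$ be an ample class on $X_0$. By Proposition~\ref{prop:hyperplane}, $D^{\mathrm{triv}}$ contains a neighbourhood of $0$ in $h^\perp$. Rational positive planes are dense among the positive planes orthogonal to $h$. Hence there is $t\in D^{\mathrm{triv}}$ such that $\oH^{1,1}(X_t,\mathbb{R})$ is defined over $\Q$. Ample rational classes are then dense in the K\"ahler cone of $X_t$.

Let $D'\subset D$ be a ball centred at $t$. By Proposition~\ref{prop:hyperplane} and Lemma~\ref{lem:closed}, we have $D'\cap a^\perp\subset D^{\mathrm{triv}}$ for every K\"ahler class $a$ of $X_t$. Fix one such class. Since $h^{1,1}\geq3$, there is $z\in D'\cap a^\perp$ whose real and imaginary parts are linearly independent. For every $z'$ close to $z$, the orthogonal complement of $\langle\operatorname{Re}z',\operatorname{Im}z'\rangle$ still meets the K\"ahler cone. Therefore $D^{\mathrm{triv}}$ contains a non-empty open set $U$.

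For very general $s\in U$, no non-zero rational class is orthogonal to $\sigma_s$. Moreover, $\pm\mathrm{id}$ are the only automorphisms of $\oH^2(X_s,\Z)$ having $\sigma_s$ as an eigenvector. Since $-\mathrm{id}$ does not preserve the K\"ahler cone, we get $\Aut(X_s)=\Aut_0(X_s)=1$. Finally, $X_s$ is terminal and $\Q$-factorial with simply connected smooth locus, as these properties are preserved by small locally trivial deformations. \qed

\section{Quotients of abelian varieties by Weyl groups}\label{sec:Weyl}
Let $R$ be a root system of type $G_2$, $F_4$ or $E_8$, with rank $n$, root lattice $Q$ and Weyl group $W$. We use three standard properties of these types:
\begin{itemize}
\item $Q$ is also the weight lattice, so its dual $Q^\vee$ is generated by the coroots;
\item $W$ is the full isometry group of $Q$, and in particular $-1\in W$;
\item the representation $Q\otimes\C$ of $W$ is irreducible.
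\end{itemize}
Let $A$ be an abelian surface with $\End(A)=\Z$, and put
\[ T=\Hom(Q,A)=A\otimes Q^\vee. \]
The quotients $T/W$ were studied in \cite{BDL} as moduli spaces of flat bundles on $A$.

The variety $T$ has no non-zero $W$-invariant holomorphic $1$-form, and its invariant holomorphic $2$-forms are the multiples of a symplectic one. So $T/W$ is a primitive symplectic variety of dimension $2n$, with $b_2=b_2(A)=6$. By \cite[Corollary~1.4.3]{BCHM} there is a crepant projective birational morphism
\[ \nu\colon X_R\longrightarrow T/W \]
such that $X_R$ is $\Q$-factorial and terminal. It is primitive symplectic with $b_2\geq6$. For $G_2$ one can take the orbifold obtained from a generalised Kummer fourfold and the involution $-1$, which is studied in \cite{KaMe}.

\begin{thm}\label{thm:Weyl}
The variety $X_R$ has a locally trivial deformation $X$ that is solitary and singular. Every K\"ahler resolution of $X$ is simple and simply connected, and has no correspondence with any compact K\"ahler manifold with torsion canonical class.
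\end{thm}

\subsection{The geometry of $X_R$}
Every coroot is primitive in $Q^\vee$. Hence, for $x\in T$ and $\alpha\in R$,
\begin{equation}\label{eq:fixed}
s_\alpha(x)=x\quad\Longleftrightarrow\quad x(\alpha)=0.
\end{equation}
The fixed locus of a reflection has codimension $2$ in $T$, and that of any other non-trivial element has codimension at least $4$. The smooth locus of $T/W$ is thus the image of the locus where $W$ acts freely. Its fundamental group is $\Lambda\rtimes W$, where $\Lambda=\oH_1(A,\Z)\otimes Q^\vee$.

\begin{lem}\label{lem:sing}
The variety $X_R$ is singular.
\end{lem}
\begin{proof}
We first find a homomorphism $x\colon Q\to A[2]\cong(\Z/2)^4$ that vanishes on no root. For $G_2$ and $F_4$, take any embedding of $Q/2Q$ in $A[2]$; this works because roots are primitive in $Q$. For $E_8$, the quadratic form $\frac12(y,y)$ on $Q/2Q$ vanishes on a subspace of dimension $4$, and it takes the value $1$ on roots. We choose $x$ with this subspace as its kernel modulo $2Q$.

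The stabiliser of $x$ contains $-1$, and by \eqref{eq:fixed} it contains no reflection. So $T/W$ is singular and terminal near the image of $x$, and $\nu$ has no exceptional divisor there. Since $T/W$ is $\Q$-factorial, $\nu$ is an isomorphism over a neighbourhood of this point.
\end{proof}

\begin{lem}\label{lem:pi1}
The smooth locus of $X_R$ is simply connected.
\end{lem}
\begin{proof}
It contains $(T/W)_{\reg}$ as a dense Zariski open subset, so its fundamental group is a quotient of $\Lambda\rtimes W$. As the coroots generate $Q^\vee$, this last group is generated by the affine reflections $(\lambda\otimes\alpha^\vee,s_\alpha)$, with $\lambda\in\oH_1(A,\Z)$ and $\alpha\in R$.

Each of them fixes an affine subspace of codimension $2$ in the universal cover of $T$. It generates the local fundamental group of $T/W$ at the image of a general point of this subspace, where the singularity is $\C^2/{\pm1}\times\C^{2n-2}$. The singular locus of $X_R$ has codimension at least $4$, so $\nu$ is a resolution over such a point. A resolution of this germ is simply connected. Hence all the generators become trivial.
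\end{proof}

\begin{lem}\label{lem:autW}
We have $\Aut_0(X_R)=1$.
\end{lem}
\begin{proof}
An element $g\in\Aut_0(X_R)$ preserves the pull-back of an ample line bundle on $T/W$, so it descends to $T/W$. The subgroup $\Lambda\subset\Lambda\rtimes W$ is characteristic, since it consists of the elements with finitely many conjugates. Hence $g$ lifts to an automorphism $x\mapsto u(x)+b$ of $T$ that normalises $W$.

As $\End(A)=\Z$, the linear part $u$ comes from an automorphism of $Q$ normalising $W$. By irreducibility it multiplies the invariant form by a positive scalar, which is $1$ because the determinant is $\pm1$. So $u\in W$, and we may assume that $u=1$. The translation by $b$ normalises $W$ only if $b$ is fixed by $W$. By \eqref{eq:fixed}, $b$ then vanishes on all roots, that is, $b=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Weyl}}
By Lemmas~\ref{lem:pi1} and~\ref{lem:autW}, Theorem~\ref{thm:def} gives a solitary locally trivial deformation $X$ of $X_R$. It is singular by Lemma~\ref{lem:sing}. A resolution $M$ of $X$ is simply connected, because $X_{\reg}$ is. Simplicity and the existence of a correspondence are bimeromorphic properties, so the other assertions about $M$ follow from Theorem~\ref{thm:solitary}. \qed

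\section{Moduli spaces of sheaves on K3 surfaces}\label{sec:moduli}
Fix $m,d\geq2$ and a K3 surface $S$ with $\Pic(S)=\Z H$, where $H$ is ample and $H^2=2d$. Put $w=(0,H,1)$ and $v=mw$. Let $M_v$ be the moduli space of $H$-semistable sheaves on $S$ with Mukai vector $v$.

\begin{thm}\label{thm:moduli}
The variety $M_v$ has a locally trivial deformation $X$ that is solitary and is not an orbifold. Every K\"ahler resolution of $X$ is simple and simply connected, and has no correspondence with any compact K\"ahler orbifold with torsion canonical class.
\end{thm}

\subsection{Singularities}
We rely on the following results of Kaledin, Lehn and Sorger, and of Perego and Rapagnetta.

\begin{thm}[\cite{KLS,PR,PR2}]\label{thm:PR}
The space $M_v$ is a projective primitive symplectic variety of dimension $2dm^2+2$, with $b_2=23$. It is locally factorial, its singular locus has codimension at least $4$, and its smooth locus is simply connected.
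\end{thm}

\begin{lem}\label{lem:notorb}
The variety $M_v$ is not an orbifold.
\end{lem}
\begin{proof}
Let $E_1\not\cong E_2$ be stable sheaves with Mukai vectors $w$ and $(m-1)w$. Then $r=\dim\operatorname{Ext}^1(E_1,E_2)=2d(m-1)\geq4$. By formality (\cite{BZ}), the germ of $M_v$ at a polystable sheaf $E$ is that of the symplectic reduction of $\operatorname{Ext}^1(E,E)$ by $\Aut(E)$. For $E=E_1\oplus E_2$, this reduction is the product of a vector space with
\[ \{(x,y)\in\C^r\times(\C^r)^*\mid y(x)=0\}/\!\!/\C^*. \]
The latter is the singular cone of traceless $r\times r$ matrices of rank at most one. Its smooth locus is the complement of the zero section in $T^*\mathbb{P}^{r-1}$, which is simply connected for $r\geq3$. So $[E]$ is a singular point with trivial local fundamental group, and it cannot be a quotient singularity.
\end{proof}

\subsection{Automorphisms of the Beauville--Mukai system}
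The Fitting support defines a lagrangian fibration $p\colon M_v\to|mH|$. Its fibre over an integral curve $C$ is a compactified Jacobian of $C$.

\begin{prop}[cf.\ \cite{DO}]\label{prop:autM}
We have $\Aut_0(M_v)=1$.
\end{prop}
\begin{proof}
Let $g\in\Aut_0(M_v)$. It preserves every line bundle. So it has finite order by Lemma~\ref{lem:MM}, and it induces a projective transformation $\bar g$ of $|mH|$.

We first show that $\bar g$ is the identity. The class $mH$ is very ample, and the singular members of $|mH|$ form the dual variety $S^\vee$, an irreducible hypersurface. The general point of $S^\vee$ is a curve with a single node. This curve is integral, because any two curves on $S$ have intersection number at least $2d$. The fibre of $p$ over it is singular, whereas the fibres outside $S^\vee$ are smooth. Hence $\bar g$ preserves $S^\vee$. By biduality, its transpose preserves the non-degenerate surface $S\subset|mH|^\vee$. A K3 surface of Picard rank one and degree greater than $2$ has no non-trivial automorphism (\cite[Corollary~15.2.12]{Huy}). It follows that $\bar g=\mathrm{id}$.

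Thus $g$ acts on the fibre over every smooth curve $C$, which is a torsor under $\Pic^0(C)$. The symplectic form identifies the vector fields on this fibre with the cotangent space of $|mH|$ at $[C]$. Since $g$ preserves the symplectic form, it fixes these vector fields, so it is a translation. If $k$ is the order of $g$, the translation vectors define a class $\xi\in\oH^1(C,\Z/k)$ that is invariant under the monodromy over $|mH|\setminus S^\vee$.

By the Picard--Lefschetz formula, $\langle\xi,\delta\rangle\,\delta=0$ modulo $k$ for every vanishing cycle $\delta$. The cycle $\delta$ is primitive, because the corresponding nodal curve is integral. So $\langle\xi,\delta\rangle=0$. The vanishing cycles generate $\oH_1(C,\Z)$, because $\oH_1(S,\Z)=0$. Therefore $\xi=0$ and $g=\mathrm{id}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moduli}}
By Theorem~\ref{thm:PR} and Proposition~\ref{prop:autM}, the variety $M_v$ satisfies the hypotheses of Theorem~\ref{thm:def}. It therefore has a solitary locally trivial deformation $X$, which is not an orbifold by Lemma~\ref{lem:notorb}. A resolution of $X$ is simply connected because $X_{\reg}$ is, and the remaining assertions follow from Theorem~\ref{thm:solitary}. \qed

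\end{document}
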